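\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\OO{{\mathcal O}}
\def\FF{{\mathcal F}}
\def\MM{{\mathcal M}}
\def\mm{{\mathfrak m}}
\def\ord{\operatorname{ord}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{Zeros of forms over fields of power series in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an algebraically closed field $\kappa$, we consider forms over the
fraction field of $\kappa[[x_1,\ldots,x_n]]$. We prove that a form of degree
$d$ has a non-trivial zero as soon as its number of variables exceeds a bound
depending only on $d$ and $n$. For a diagonal form of degree prime to the
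characteristic, $28\,n!\,d^n$ variables are enough, whereas $d^n$ are not.
The upper bound holds for function fields over all strictly henselian
Noetherian local domains.
\end{abstract}

\section{Introduction}\label{sect:intro}
A form (a homogeneous polynomial of positive degree) over a field $F$ is
\emph{isotropic} if it has a non-trivial zero over $F$. It is \emph{diagonal}
if it is written as
\begin{equation}\label{eq:form}
a_1X_1^d+\cdots+a_NX_N^d,\qquad a_i\in F.
\end{equation}
Let $u(d,F)$ be the supremum of the numbers of variables of anisotropic forms
of degree $d$. Let $u_{\rm diag}(d,F)$ be the same supremum for diagonal forms
(see, e.\,g., \cite{Pum}). The field is $C_n$ if $u(d,F)\le d^n$ for all $d$.
Following \cite{BDS}, it is a \emph{Brauer field} if all the numbers
$u_{\rm diag}(d,F)$ are finite. By a theorem of Brauer \cite{Bra}, all the
numbers $u(d,F)$ are then finite too.

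Let $\kappa$ be algebraically closed. A function field in $n$ variables over
$\kappa$ is $C_n$ (\cite{Lang}, \cite{Nag}), and so is the iterated Laurent
series field $\kappa((x_1))\cdots((x_n))$ (\cite{Gre}). The corresponding
question for the fraction field $\kappa((x_1,\ldots,x_n))$ of
$\kappa[[x_1,\ldots,x_n]]$ is an old one. For $n=2$, the bound $d^2$ for
diagonal forms was deduced from the Weierstrass preparation theorem in
\cite{CDLR}. Quadratic forms over two-dimensional henselian domains were
studied in \cite{CTOP}, and quadratic forms over $\kappa((x_1,x_2,x_3))$ in
\cite{Hu}. Beyond these cases, the first problem is whether there is any bound
at all. We have found none in the literature for $d\ge3$, $n\ge3$, or for
$d=2$, $n\ge4$.

In this paper the finiteness problem is solved for all $n$ and $d$: the field
$\kappa((x_1,\ldots,x_n))$ is a Brauer field (Theorem~\ref{theo:brauer}). For
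diagonal forms we also find the order of growth in $d$, which is the one
predicted by the property $C_n$. Namely, for $d$ invertible in $\kappa$,
$$
d^n\ \le\ u_{\rm diag}\bigl(d,\kappa((x_1,\ldots,x_n))\bigr)\ <\ 28\,n!\,d^n .
$$
The upper bound (Theorem~\ref{theo:diag}) is proved for function fields over
any strictly henselian Noetherian local domain, in equal or mixed
characteristic. Neither excellence nor resolution of singularities of the
domain is needed. We do not prove the property $C_n$ itself.

We look for the unknowns $X_i$ in finitely generated modules, chosen so that
the equation has a smooth solution modulo the maximal ideal. Two ideas come
from the Waring problem for polynomials. The first is to show that sums of
$d$-th powers are dense by computing a differential, as Fr\"oberg, Ottaviani
and Shapiro do in \cite{FOS}. The second is that every vector is a sum of two
general ones, which Blekherman and Teitler use in \cite{BT}. Our model of the
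field is a version of the tropical compactifications of \cite{Tev} (see also
\cite{BG}). The main difficulty is that the boundary of this model has an
unbounded number of components, so that one unknown has to serve many of them.
It is overcome by the ideals (\ref{eq:nu}) below.

Section~\ref{sect:model} constructs the model from the valuations of the
field. Section~\ref{sect:systems} introduces systems of monomial ideals and
contains two lemmas on their sections. The inductive construction is carried
out in Section~\ref{sect:construction}. It is applied to diagonal forms in
Section~\ref{sect:diag} and to arbitrary ones in Section~\ref{sect:general}.

\section{Valuations and a toric model of a form}\label{sect:model}
Let $A$ be a henselian Noetherian local domain with maximal ideal $\mm$ and
separably closed residue field $\kappa$. Let $F$ be a finitely generated
extension of the fraction field $K$ of $A$, and put
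$$
n=\dim A+\operatorname{trdeg}(F/K).
$$
Until the end of Section~\ref{sect:diag}, the integer $d\ge2$ is invertible
in $\kappa$.

All toric schemes below are split, are defined over $A$, and correspond to
finite regular fans (not necessarily complete); see \cite{CLS} for the toric
constructions. The \emph{boundary} is the complement of the torus.

\begin{definition}
A toric scheme is \emph{$s$-coloured} if each prime boundary divisor is given
one of $s$ colours in such a way that different divisors of the same colour
are disjoint.
\end{definition}

A prime boundary divisor $E$ of an $s$-coloured scheme is an
$(s-1)$-coloured toric scheme: its boundary divisor $E\cap E'$ inherits the
colour of $E'$.

\begin{lemma}\label{lem:dim}
Let $S$ be $s$-coloured and let $Z\subset S\otimes\kappa$ be a closed
subscheme which is projective over $\kappa$. Then $\dim Z\le s$.
\end{lemma}

\begin{proof}
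We may assume that $Z$ is irreducible of positive dimension. The torus is
affine, so $Z$ meets a prime boundary divisor $E$. Since $E$ is Cartier,
$\dim(Z\cap E)\ge\dim Z-1$. Now use induction on $s$.
\end{proof}

Elements $a_1,\ldots,a_N\in F^*$ define an $F$-point $a$ of the torus
$\mathbb G_m^N$.

\begin{lemma}\label{lem:model}
There is an $n$-coloured toric scheme $S$ with torus $\mathbb G_m^N$ such that
the closure $Y$ of the image of $a$ in $S$ is projective over $A$.
\end{lemma}

\begin{proof}
Let $v$ be a valuation of $F$ which is non-negative on $A$. By Abhyankar's
inequality \cite{Abh}, its restriction to $K$ has rational rank at most
$\dim A$. Hence $v$ has rational rank at most $n$, and the lattice
$$
\Lambda_v=\{m\in\Z^N: v(a^m)=0\}
$$
has rank at least $N-n$. The condition $\Lambda_{v'}\supset\Lambda_v$ defines
an open neighbourhood of $v$ in the Riemann--Zariski space of $F$ over $A$.
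This space is quasi-compact. Therefore there are finitely many lattices
$\Lambda_1,\ldots,\Lambda_l$ of rank at least $N-n$ such that every
$\Lambda_v$ contains one of them.

Choose a basis of each $\Lambda_j$. Choose a regular projective complete fan
in $\R^N$ on each cone of which every vector of these bases is either
non-negative or non-positive. Let the centre of $v$ on the corresponding
toric scheme lie in the orbit of a cone $\sigma$, and let
$\Lambda_j\subset\Lambda_v$. For a basis vector $m$ of $\Lambda_j$, one of the
characters $\chi^{\pm m}$ is regular at the centre. It does not vanish there,
because $v(a^m)=0$. Hence $m$ is orthogonal to $\sigma$. It follows that
$\dim\sigma\le n$.

Every point of the closure of $a$ is the centre of some $v$. Thus the closure
lies in the open subset defined by the cones of dimension at most $n$. Pass to
the barycentric subdivision of the fan, which is again regular and projective,
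and let $S$ be the preimage of this open subset. The closure of $a$ in the new
projective scheme lies in $S$. Each ray of the fan of $S$ is the barycentre of
an old cone of dimension between $1$ and $n$. We take this dimension as its
colour.
\end{proof}

\section{Systems of monomial ideals and their sections}\label{sect:systems}
Let $S$ be a toric scheme and let $Z\subset S\otimes\kappa$ be a closed
subscheme (possibly empty or non-reduced) which is projective over $\kappa$.
Fix a very ample line bundle $H$ on $Z$.

By a \emph{monomial ideal} we mean a coherent fractional ideal on $S$ which is
generated by characters on each affine toric chart. Let
$\delta\subset\OO_S$ be the invertible ideal of the boundary. A non-zero
monomial ideal lies between $\delta^C$ and $\delta^{-C}$ for $C$ large enough.

For a coherent sheaf $\FF$ on $S$ and a line bundle $P$ on $Z$, put
$$
\Gamma(\FF,P)=H^0(Z,\FF|_Z\otimes P).
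$$
Here $\FF|_Z$ is the pull-back as a module. For $\FF'\subset\FF$, we denote by
$[\FF']$ the image of $\Gamma(\FF',P)$ in $\Gamma(\FF,P)$. Restriction to $Z$
is right exact. Therefore, by Serre's vanishing theorem, after $P$ is
multiplied by a high power of $H$ we have
\begin{equation}\label{eq:serre}
\Gamma(\FF,P)/[\FF']=\Gamma(\FF/\FF',P),\qquad
[\FF'+\FF'']=[\FF']+[\FF''].
\end{equation}
In what follows $P=P_0\otimes H^k$ with $P_0$ fixed and $k\gg0$. Each argument
involves finitely many sheaves, all chosen before $k$, and we use
(\ref{eq:serre}) for them without comment.

Let $a_i$, $i\in B$, be a finite family of characters of the torus of $S$. A
\emph{system} is a family of monomial ideals $I_i$, $i\in B$, not all zero. Put
$$
W=\sum_{i\in B}a_iI_i^d .
$$
Multiplication defines a polynomial map of finite-dimensional vector spaces
$$
\Phi:\bigoplus_i\Gamma(I_i,P)\to\Gamma(W,P^d),\qquad
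\Phi(X)=\sum_ia_iX_i^d .
$$
For a point $X$ and a line bundle $M$ on $Z$, it also defines a linear map
$$
D_X^M:\bigoplus_i\Gamma(I_i,P\otimes M)\to\Gamma(W,P^d\otimes M),\qquad
D^M_X(h)=d\sum_ia_iX_i^{d-1}h_i .
$$
For $M=\OO_Z$ this is the differential of $\Phi$ at $X$.

\begin{definition}\label{def:solvable}
A system is \emph{solvable on $Z$} if, for every line bundle $P_0$ and every
finite set $\MM$ of line bundles on $Z$, the following holds for all $k\gg0$.
Each $w\in\Gamma(W,P^d)$ equals $\Phi(X)$ for some $X$ such that all the maps
$D_X^M$, $M\in\MM$, are surjective.
\end{definition}

We always assume that $\OO_Z\in\MM$. An invertible ideal $t$ is also regarded
as a line bundle on $Z$, so that $\Gamma(t\FF,P)=\Gamma(\FF,P\otimes t)$.

\begin{lemma}\label{lem:lift}
Fix a system, an invertible monomial ideal $t\subset\OO_S$ and an integer
$\rho\ge1$, and let $k\gg0$. Assume that $\Phi(X)\equiv w$ modulo $[tW]$ and
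that $D_X^{M\otimes t^l}$ is surjective modulo $[tW]$ for all $M\in\MM$ and
$0\le l<\rho$. Then there is $X'$ such that $\Phi(X')\equiv w$ modulo
$[t^\rho W]$ and $D^M_{X'}$ is surjective modulo $[t^\rho W]$ for all
$M\in\MM$.
\end{lemma}

\begin{proof}
The assumptions are preserved when $X_i$ is changed by an element of
$[tI_i]$. They imply that $D^M_X$ maps $\bigoplus_i[t^lI_i]$ onto
$[t^lW]/[t^{l+1}W]$ for $0\le l<\rho$. This gives surjectivity modulo
$[t^\rho W]$.

Suppose that $w-\Phi(X)\in[t^lW]$ with $1\le l<\rho$. Choose
$h\in\bigoplus_i[t^lI_i]$ such that $D_X^{\OO}(h)\equiv w-\Phi(X)$ modulo
$[t^{l+1}W]$. The terms of $\Phi(X+h)$ of degree at least two in $h$ belong to
$[t^{2l}W]$. Hence $w-\Phi(X+h)\in[t^{l+1}W]$. Repeating this gives $X'$.
\end{proof}

For $s\ge0$, put
$$
T_s=(s+1)\binom{sd}{s}.
$$
The next lemma is a coarse analogue, for arbitrary projective schemes, of the
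computation in \cite{FOS}. We write $L(k)$ for $L\otimes H^k$.

\begin{lemma}\label{lem:powers}
Let $\dim Z\le s$ and let $Q,L_1,\ldots,L_{T_s}$ be line bundles on $Z$. For
$k\gg0$ and general $X_i\in H^0(L_i(k))$, the map
$$
\bigoplus_iH^0\bigl(Q\otimes L_i^{1-d}(k)\bigr)\to H^0(Q(dk)),\qquad
h\mapsto\sum_iX_i^{d-1}h_i,
$$
is surjective.
\end{lemma}

\begin{proof}
Surjectivity is an open condition, so one example is enough. If $s=0$, take a
nowhere vanishing $X_1$.

Let $s\ge1$. The field $\kappa$ is infinite, so there are
$z_0,\ldots,z_s\in H^0(H)$ without common zeros. They define a finite map
$Z\to\mathbb P^s$. Hence $\bigoplus_{j\ge0}H^0(Q(j))$ is a finite module over
$\kappa[z_0,\ldots,z_s]$. Let it be generated in degrees at most $j_0$.

Put $m=s(d-1)$. Write $k=k_0+me$, where $k_0$ belongs to a fixed set of $m$
consecutive integers. We take these integers so large that $dk_0\ge j_0$ and
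all $L_i(k_0)$ are globally generated. There are $\binom{sd}{s}$ exponents
$\alpha\in\Z_{\ge0}^{s+1}$ with $|\alpha|=m$. Assign a separate group of $s+1$
indices to each of them. In the group of $\alpha$, choose sections
$\xi_i\in H^0(L_i(k_0))$ without common zeros and put
$X_i=\xi_iz^{e\alpha}$.

The sections $\xi_i^{d-1}$ of one group define a surjection of sheaves onto
$Q(k+(d-1)k_0)$. It is surjective on global sections for $k\gg0$. Thus the
image of our map contains
$$
z^{(d-1)e\alpha}\,H^0\bigl(Q(dk-(d-1)em)\bigr)
$$
for every $\alpha$. It remains to see that every monomial $z^\beta$ with
$|\beta|\ge dk-j_0$ is divisible by some $z^{(d-1)e\alpha}$. We have
$|\beta|\ge dme$, and so
$$
\sum_{j=0}^s\left\lfloor\frac{\beta_j}{(d-1)e}\right\rfloor>
\frac{dm}{d-1}-(s+1)=m-1 .
$$
Therefore such an $\alpha$ exists.
\end{proof}

\section{The construction of a solvable system}\label{sect:construction}
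Define integers $N_s$ by
\begin{equation}\label{eq:N}
N_0=2,\qquad N_s=2T_s+s\,d\,N_{s-1}.
\end{equation}
This section contains the proof of the following statement.

\begin{proposition}\label{prop:main}
Let $S$ be $s$-coloured and let $Z$ be as in Section~\ref{sect:systems}. For
any family of characters $a_i$, $i\in B$, with $|B|\ge N_s$, there is a system
which is solvable on $Z$.
\end{proposition}

We use induction on $s$. Choose disjoint subsets $G_1,G_2,B_1,\ldots,B_s$ of
$B$ with $|G_1|=|G_2|=T_s$ and $|B_c|=dN_{s-1}$. The unknowns from $B_c$ will
solve the equation along the divisors of colour $c$. Those from
$G=G_1\cup G_2$ will remove the remaining error. For all other indices put
$I_i=0$.

Assume for the moment that the boundary is not empty. Number the colours which
occur by $1,\ldots,r$, and read these numbers modulo $r$. Let $t_E$ be the
ideal of a prime boundary divisor $E$, and let $t_c$ be the product of the
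$t_E$ of colour $c$. Thus $\delta=t_1\cdots t_r$.

\subsubsection*{The system attached to a divisor.}
Let $E$ have colour $c$. By the pigeonhole principle there are an integer $e$
and a subset $B_E\subset B_c$ with $N_{s-1}$ elements such that
$$
\ord_Ea_i=e+dq_i,\qquad q_i\in\Z,\quad i\in B_E .
$$
Take a character $u$ with $\ord_Eu=1$. Then $a_i'=a_iu^{-e-dq_i}$ is a
character of the torus of $E$. By induction there is a system $I_i'$,
$i\in B_E$, on $E$ for these characters which is solvable on the scheme
$Z\cap E$. Put $W'=\sum a_i'(I_i')^d$.

Let $U_E$ be the union of the affine toric charts which meet $E$. It is the
total space of a line bundle, with toric projection $p:U_E\to E$. Extend the
ideal $u^{-q_i}p^*I_i'$ from $U_E$ to a monomial ideal $I_{i,E}$ on $S$. (For
instance, intersect its direct image with $\delta^{-C}$ for large $C$.) Put
$$
W_E=\sum_{i\in B_E}a_iI_{i,E}^d .
$$
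Since $p$ is flat, $W_E=u^ep^*W'$ on $U_E$. Hence the restrictions of
$I_{i,E}$ and $W_E$ to $E$ are identified with $I_i'$ and $W'$, compatibly
with the multiplication maps.

\subsubsection*{Combining the divisors.}
Choose $C\ge0$ such that
$$
\delta^C\subset W_E,\qquad a_iI_{i,E_1}\cdots I_{i,E_d}\subset\delta^{-C}
$$
for all $E$ and all products which are defined. Put $b=C+1$ and $R=dbr$. Let
$\langle j\rangle\in\{0,\ldots,r-1\}$ be the residue of $j$ modulo $r$. For a
colour $c$ and a divisor $E$ of this colour, define invertible ideals
\begin{equation}\label{eq:nu}
\mu_c=\prod_{l=1}^rt_l^{\,b\langle l-c\rangle},\qquad
\nu_E=\mu_c\,(t_ct_E^{-1})^R .
\end{equation}
Put
$$
J_{i,E}=\nu_EI_{i,E},\qquad V_E=\nu_E^dW_E,\qquad V=\sum_EV_E .
$$

\begin{lemma}\label{lem:absorb}
The following inclusions hold.
\begin{enumerate}
\item[1)] $t_E^{dR}V_E\subset\delta V$ for every $E$.
\item[2)] $a_iJ_{i,E_1}\cdots J_{i,E_d}\subset\delta V$ if
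$i\in B_{E_1}\cap\cdots\cap B_{E_d}$ and the divisors $E_1,\ldots,E_d$ are not
all equal.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisors $E$ of colour $c$ are disjoint, so the ideals
$(t_ct_E^{-1})^{dR}$ generate $\OO_S$. Hence $V\supset\delta^C\mu_c^d$ for
every $c$. Comparing exponents in (\ref{eq:nu}), we find
$t_c^{br}\mu_c=\delta^b\mu_{c+1}$. Therefore
\begin{equation}\label{eq:absorb}
\delta^{-C}t_c^R\mu_c^d=\delta^{db-C}\mu_{c+1}^d\subset
\delta^{db-2C}V\subset\delta V .
\end{equation}
The ideal in 1) equals $t_c^{dR}\mu_c^dW_E$, so it is contained in the left
hand side of (\ref{eq:absorb}). In 2), all the divisors have the same colour
$c$, because the sets $B_c$ are disjoint. For $E\ne E'$ we have
$(t_ct_E^{-1})(t_ct_{E'}^{-1})\subset t_c$. Hence
$\nu_{E_1}\cdots\nu_{E_d}\subset t_c^R\mu_c^d$, and (\ref{eq:absorb}) applies
again.
\end{proof}

For $i\in B_1\cup\cdots\cup B_s$, put
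$$
I_i=\sum_{E:\ i\in B_E}J_{i,E}.
$$
We call these ideals the \emph{boundary system}. By
Lemma~\ref{lem:absorb}, 2), the sum of the ideals $a_iI_i^d$ over this system
is $V$.

\begin{lemma}\label{lem:boundary}
Fix $P_0$, $\MM$ and $\rho\ge1$, and let $k\gg0$. For the boundary system and
every $w\in\Gamma(V,P^d)$, there is $X$ such that $\Phi(X)\equiv w$ modulo
$[\delta^\rho V]$ and all $D_X^M$, $M\in\MM$, are surjective modulo
$[\delta^\rho V]$.
\end{lemma}

\begin{proof}
Put $\MM'=\{M\otimes\delta^j: M\in\MM,\ 0\le j<\rho\}$. Write $w$ as the sum of
the images of some elements $w_E\in\Gamma(V_E,P^d)$. Let $\Phi_E$ be the map of
the system $J_{i,E}$, $i\in B_E$.

Modulo $t_E$, this system is the system $I_i'$ twisted by the line bundle
$\nu_E$. Apply Definition~\ref{def:solvable} on $Z\cap E$, with
$P_0\otimes\nu_E$ in place of $P_0$ and with the line bundles
$$
M'\otimes t_E^l,\qquad M'\in\MM',\quad 0\le l<dR .
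$$
Lift the resulting solution to $Z$ and apply Lemma~\ref{lem:lift} with
$t=t_E$. We obtain $X_E=(X_{i,E})$ such that $\Phi_E(X_E)\equiv w_E$ modulo
$[t_E^{dR}V_E]$. Moreover, the maps $D_{X_E}^{M'}$, $M'\in\MM'$, are surjective
modulo $[t_E^{dR}V_E]$.

Put $X_i=\sum_EX_{i,E}\in\Gamma(I_i,P)$. Expand $\Phi(X)$, and expand
$D_X^{M'}(h)$ for $h_i=\sum_Eh_{i,E}$. By Lemma~\ref{lem:absorb}, 2), every
term involving two different divisors lies in $[\delta V]$. So, modulo
$[\delta V]$,
$$
\Phi(X)\equiv\sum_E\Phi_E(X_E),\qquad
D_X^{M'}(h)\equiv\sum_ED_{X_E}^{M'}(h_E).
$$
By Lemma~\ref{lem:absorb}, 1), it follows that $\Phi(X)\equiv w$ and that all
$D_X^{M'}$ are surjective modulo $[\delta V]$. Now apply
Lemma~\ref{lem:lift} with $t=\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
If the boundary is not empty, choose invertible monomial ideals $I_i$,
$i\in G$, with $a_iI_i^d\subset V$, and add them to the boundary system. Then
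$W=V$. Choose an invertible monomial ideal $Q$ contained in all $a_iI_i^d$,
$i\in G$, and choose $\rho\ge1$ with $\delta^\rho V\subset Q$. If the boundary
is empty (in particular, if $s=0$), put $I_i=\OO_S$ for $i\in G$ and $I_i=0$
otherwise, and put $Q=W=\OO_S$.

In both cases let
$$
Q_i=a_i^{-1}I_i^{1-d}Q\subset I_i,\qquad i\in G .
$$
Fix $P_0$ and $\MM$, and let $k\gg0$. By Lemmas~\ref{lem:dim}
and~\ref{lem:powers}, there are $X_i^0\in\Gamma(I_i,P)$, $i\in G$, such that
the maps
\begin{equation}\label{eq:onto}
\bigoplus_{i\in G_j}\Gamma(Q_i,P\otimes M)\to\Gamma(Q,P^d\otimes M),\qquad
h\mapsto d\sum_{i\in G_j}a_i(X_i^0)^{d-1}h_i,
\end{equation}
are surjective for $j=1,2$ and all $M\in\MM$.

Let $w\in\Gamma(W,P^d)$. Apply Lemma~\ref{lem:boundary} to
$w-\sum_{i\in G}a_i(X_i^0)^d$. It gives $X_i$, $i\notin G$, such that
$$
w-\sum_{i\in G}a_i(X_i^0)^d-\sum_{i\notin G}a_iX_i^d
$$
is the image of some $w_0\in\Gamma(Q,P^d)$. Moreover, the summands with
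$i\notin G$ already make each $D_X^M$ surjective modulo $[Q]$. If the boundary
is empty, both statements are trivial.

For $j=1,2$, consider the polynomial map
$$
\psi_j:\bigoplus_{i\in G_j}\Gamma(Q_i,P)\to\Gamma(Q,P^d),\qquad
\psi_j(h)=\sum_{i\in G_j}\sum_{l=1}^d\binom dl a_i(X_i^0)^{d-l}h_i^l .
$$
It is well defined because $a_iI_i^{d-1}Q_i=Q$: in each term one factor $h_i$
is regarded as a section of $Q_i$, and the others as sections of $I_i$. The
image of $\psi_j(h)$ in $\Gamma(W,P^d)$ is
$\sum_{i\in G_j}a_i\bigl((X_i^0+h_i)^d-(X_i^0)^d\bigr)$.

Let $\Omega_j$ be the set of those $h$ for which all the maps (\ref{eq:onto})
for $G_j$ remain surjective when $X^0$ is replaced by $X^0+h$. It is open and
contains $0$. The condition for $M=\OO_Z$ says that $\psi_j$ is smooth on
$\Omega_j$. Since $\kappa$ is separably closed, $\psi_j(\Omega_j(\kappa))$ is
the set of $\kappa$-points of a non-empty open subset of the vector space
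$\Gamma(Q,P^d)$. Hence the sets $\psi_1(\Omega_1(\kappa))$ and
$w_0-\psi_2(\Omega_2(\kappa))$ intersect.

Take $h_i$, $i\in G$, corresponding to a point of the intersection, and put
$X_i=X_i^0+h_i$. Then $\Phi(X)=w$. The image of $D_X^M$ contains $[Q]$, by the
definition of $\Omega_1$. We have seen that $D^M_X$ is surjective modulo
$[Q]$. So it is surjective.
\end{proof}

\section{Zeros of a diagonal form}\label{sect:diag}

\begin{theorem}\label{theo:diag}
Let $A$ be a henselian Noetherian local domain with separably closed residue
field $\kappa$ and fraction field $K$. Let $F/K$ be a finitely generated
extension, and let $n=\dim A+\operatorname{trdeg}(F/K)$. If $d\ge2$ is
invertible in $\kappa$, then
$$
u_{\rm diag}(d,F)\ <\ N_n=
2\sum_{j=0}^n\frac{n!}{j!}\,(j+1)\binom{jd}{j}d^{\,n-j}\ <\ 28\,n!\,d^n .
$$
\end{theorem}

\begin{proof}
Consider a form (\ref{eq:form}) with $N\ge N_n$. We may assume that all $a_i$
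are non-zero. Take $S$ and $Y$ from Lemma~\ref{lem:model}, with the reduced
structure on $Y$. The generic point $\eta$ of $Y$ lies in the torus. Its
residue field is contained in $F$, and the $a_i$ are the values at $\eta$ of
the coordinate characters. Let $H$ be very ample on $Y$ and let
$Z=Y\otimes\kappa$. Proposition~\ref{prop:main} gives a system $I_i$ for the
coordinate characters which is solvable on $Z$.

Consider the finite $A$-modules
$$
\mathcal A=\bigoplus_iH^0(Y,I_i|_Y\otimes H^k),\qquad
\mathcal B=H^0(Y,W|_Y\otimes H^{dk})
$$
and the map $\Phi_Y:\mathcal A\to\mathcal B$, $X\mapsto\sum a_iX_i^d$. For a
coherent sheaf $\FF$ on $Y$, generators of $\mm$ give an exact sequence
$\FF^{\oplus g}\to\FF\to\FF|_Z\to0$. It stays exact on global sections after a
high twist. So, for $k\gg0$, the reduction of $\Phi_Y$ modulo $\mm$ is the map
$\Phi$ of Section~\ref{sect:systems} with $P=H^k$. By solvability, $\Phi$ has a
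zero at which its differential is surjective.

Choose minimal systems of generators $A^p\to\mathcal A$ and
$A^q\to\mathcal B$. Lifting the coefficients, we lift $\Phi_Y$ to a polynomial
map $A^p\to A^q$ whose reduction is $\Phi$. Since $A$ is henselian, the smooth
zero of $\Phi$ lifts to a zero of this map. We obtain $X\in\mathcal A$ with
$\Phi_Y(X)=0$. By Nakayama's lemma, the map
\begin{equation}\label{eq:final}
\mathcal A\to\mathcal B,\qquad h\mapsto d\sum_ia_iX_i^{d-1}h_i,
\end{equation}
is surjective.

Trivialize $H$ at $\eta$. The values $X_i(\eta)\in F$ form a zero of
(\ref{eq:form}). If all of them were zero, every element of $\mathcal B$ would
vanish at $\eta$, by the surjectivity of (\ref{eq:final}). This is impossible
for $k\gg0$, because $W|_Y\otimes H^{dk}$ is then globally generated and has
rank one at $\eta$. So the form is isotropic.

The formula for $N_n$ follows from (\ref{eq:N}). Since
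$\binom{jd}{j}\le(jd)^j/j!$, we have
$$
\frac{N_n}{n!\,d^n}\le2\sum_{j\ge0}\frac{(j+1)j^j}{(j!)^2}\qquad(0^0=1).
$$
The terms with $j\le6$ add up to less than $13.2$. The term with $j=6$ is
$0.63$, and each later term is less than half of the preceding one. Hence the
series has sum less than $14$.
\end{proof}

\begin{example}
Let $F=\kappa((x_1,\ldots,x_n))$ and consider the form
$$
\sum_{0\le\alpha_1,\ldots,\alpha_n<d}x_1^{\alpha_1}\cdots x_n^{\alpha_n}X_\alpha^d .
$$
For the lexicographic valuation $F^*\to\Z^n$, its non-zero terms have different
values modulo $d\Z^n$. So the form is anisotropic, and
$u_{\rm diag}(d,F)\ge d^n$. Thus the exponent of $d$ in
Theorem~\ref{theo:diag} cannot be lowered.
\end{example}

\begin{remark}
Theorem~\ref{theo:diag} also applies to the field of germs of meromorphic
functions on an irreducible complex analytic germ of dimension $n$. For
$p\nmid d$, it applies to the fraction field of the ring of power series in
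$n-1$ variables over the Witt vectors of $\overline{\mathbb F}_p$.
\end{remark}

\section{Zeros of arbitrary forms}\label{sect:general}
We use Brauer's theorem \cite{Bra} in the following form. Suppose that
$u_{\rm diag}(j,F)$ is finite for $2\le j\le d$. Then any $r$ forms of degrees
at most $d$ in sufficiently many variables vanish on a common linear subspace
of dimension $m$ defined over $F$. The required number of variables depends
only on $d$, $r$, $m$ and on upper bounds for these numbers
$u_{\rm diag}(j,F)$.

\begin{theorem}\label{theo:brauer}
Let $A$, $\kappa$, $F$ and $n$ be as in Theorem~\ref{theo:diag}, and let
$d,r,m\ge1$. Assume that one of the following conditions holds:
\begin{enumerate}
\item[1)] the characteristic of $\kappa$ is zero or greater than $d$;
\item[2)] $A$ is complete and contains a field, and $\kappa$ is algebraically
closed.
\end{enumerate}
There is a number $\beta$, depending only on $n,d,r,m$, such that any $r$
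forms over $F$ of degrees at most $d$ in at least $\beta$ variables vanish on
a common $F$-linear subspace of dimension $m$. In particular,
$\kappa((x_1,\ldots,x_n))$ is a Brauer field for every algebraically closed
field $\kappa$ and every $n$.
\end{theorem}

\begin{proof}
In case 1), combine Theorem~\ref{theo:diag} with Brauer's theorem.

In case 2), we may assume that the characteristic is a prime $p\le d$. By
Cohen's structure theorem, $A$ is finite over a power series ring over
$\kappa$. Hence $[F:F^p]=p^n$. Let $j\le d$, and write $j=qj'$, where $q$ is a
power of $p$ and $p\nmid j'$. Choose a basis $\omega_l$, $1\le l\le q^n$, of
$F$ over $F^q$. If $a_i=\sum_lb_{il}^q\omega_l$, then
$$
\sum_ia_iX_i^j=\sum_l\omega_l\Bigl(\sum_ib_{il}X_i^{j'}\Bigr)^q .
$$
So it is enough to find a common non-trivial zero of $q^n$ diagonal forms of
degree $j'$.

Let $N$ be such that every diagonal form of degree $j'$ in $N$ variables is
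isotropic. We can take $N$ from Theorem~\ref{theo:diag}, or $N=2$ if $j'=1$.
Then any $l$ such forms in $N^l$ variables have a common non-trivial zero.
Indeed, divide the variables into blocks of size $N$ and choose a non-trivial
zero of the first form in each block. On the span of these vectors the first
form vanishes, and the others are diagonal forms in $N^{l-1}$ variables. The
claim follows by induction on $l$.

Thus $u_{\rm diag}(j,F)$ is bounded in terms of $n$ and $d$ for all $j\le d$,
and Brauer's theorem applies.
\end{proof}

\begin{remark}
The bound which Brauer's theorem gives for non-diagonal forms grows much
faster than a power of $d$. Therefore Theorem~\ref{theo:brauer} does not imply
that $F$ is $C_i$ for some $i$. For diagonal forms, the factor $n!$ comes from
dividing the unknowns among the colours. Our argument does not decide whether
$28\,n!$ can be replaced by $1$.
\end{remark}

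\begin{thebibliography}{99}
\bibitem{Abh} S.~Abhyankar. On the valuations centered in a local domain.
Amer. J. Math. 78 (1956), 321--348.

\bibitem{BG} R.~Bieri, J.R.J.~Groves. The geometry of the set of characters
induced by valuations. J. Reine Angew. Math. 347 (1984), 168--195.

\bibitem{BDS} A.~Bik, J.~Draisma, A.~Snowden. Two improvements in Brauer's
theorem on forms. arXiv:2401.02067.

\bibitem{BT} G.~Blekherman, Z.~Teitler. On maximum, typical and generic ranks.
Math. Ann. 362 (2015), 1021--1031.

\bibitem{Bra} R.~Brauer. A note on systems of homogeneous algebraic equations.
Bull. Amer. Math. Soc. 51 (1945), 749--755.

\bibitem{CDLR} M.D.~Choi, Z.D.~Dai, T.Y.~Lam, B.~Reznick. The Pythagoras number
of some affine algebras and local algebras. J. Reine Angew. Math. 336 (1982),
45--82.

\bibitem{CTOP} J.-L.~Colliot-Th\'el\`ene, M.~Ojanguren, R.~Parimala. Quadratic
forms over fraction fields of two-dimensional Henselian rings and Brauer groups
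of related schemes. In: Algebra, Arithmetic and Geometry (Mumbai, 2000), Tata
Inst. Fund. Res., 2002, 185--217.

\bibitem{CLS} D.~Cox, J.~Little, H.~Schenck. Toric Varieties. Graduate Studies
in Mathematics 124, Amer. Math. Soc., 2011.

\bibitem{FOS} R.~Fr\"oberg, G.~Ottaviani, B.~Shapiro. On the Waring problem for
polynomial rings. Proc. Natl. Acad. Sci. USA 109 (2012), 5600--5602.

\bibitem{Gre} M.J.~Greenberg. Rational points in Henselian discrete valuation
rings. Publ. Math. IH\'ES 31 (1966), 59--64.

\bibitem{Hu} Y.~Hu. The Pythagoras number and the $u$-invariant of Laurent
series fields in several variables. J. Algebra 426 (2015), 243--258.

\bibitem{Lang} S.~Lang. On quasi algebraic closure. Ann. of Math. 55 (1952),
373--390.

\bibitem{Nag} M.~Nagata. Note on a paper of Lang concerning quasi algebraic
closure. Mem. Coll. Sci. Univ. Kyoto, Ser. A, 30 (1957), 237--241.

\bibitem{Pum} S.~Pumpl\"un. Diagonal forms of higher degree over function fields
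of $p$-adic curves. arXiv:1705.08159.

\bibitem{Tev} J.~Tevelev. Compactifications of subvarieties of tori. Amer. J.
Math. 129 (2007), 1087--1104.
\end{thebibliography}

\end{document}
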